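\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\im}{Im}

\title[Mutual singularity of equilibrium measures]{Mutual singularity of equilibrium measures of surface automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be loxodromic automorphisms of $\C^2$, or of a complex projective surface, with no common iterate. We prove that their equilibrium measures are mutually singular, unless both are Kummer examples. It follows that two loxodromic polynomial automorphisms with the same Julia set have a common iterate. It also follows that, over $\overline{\mathbb Q}$, a non-elementary group of automorphisms of a projective surface whose finite orbits are Zariski dense is a Kummer group, whether or not it contains parabolic elements.
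\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be either $\C^2$ or a smooth complex projective surface. An automorphism $f$ of $X$, polynomial in the first case, is \textbf{loxodromic} if its dynamical degree $\lambda_f$ is larger than $1$. It then has two Green currents $T_f^\pm$, and its \textbf{equilibrium measure}
$$\mu_f:=T_f^+\wedge T_f^-$$
is its unique measure of maximal entropy. We say that $f$ and $g$ have a \textbf{common iterate} if $f^n=g^m$ for some non-zero $n,m\in\Z$. In that case $\mu_f=\mu_g$. This paper is about the converse.

\subsection{Julia sets}
Suppose that $X=\C^2$. Let $K_f^+$ and $K_f^-$ be the sets of points with bounded forward and backward orbit. There are three usual Julia sets,
$$J^*_f:=\supp\mu_f\ \subset\ J_f:=\partial K_f^+\cap\partial K_f^-\ \subset\ K_f:=K_f^+\cap K_f^-.$$
It is natural to ask whether these compact sets determine $f$ up to iteration. Dujardin \cite[Remark 4.5]{Du3} recently proposed an approach, conditional on the existence of a certain stationary measure. We answer the question unconditionally.

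\begin{thm}\label{thmA}
Let $f$ and $g$ be loxodromic automorphisms of $\C^2$. If $J^*_f=J^*_g$, or $J_f=J_g$, or $K_f=K_g$, then $f$ and $g$ have a common iterate.
\end{thm}

The difficulty is that $f$ and $g$ need not be in H\'enon form in the same coordinates. Potential theory then shows that $\mu_f$ and $\mu_g$ have the same null sets, but not that they are equal. So we have to work with a measure class instead of a $\langle f,g\rangle$-invariant measure. It turns out that any overlap between the two measures is enough.

\begin{thm}\label{thmB}
Let $f$ and $g$ be loxodromic automorphisms of $\C^2$ with no common iterate. Then $\mu_f$ and $\mu_g$ are mutually singular.
\end{thm}

No assumption is made on the Jacobians or on the field of definition.

\subsection{Finite orbits}
Suppose now that $X$ is projective. On an abelian surface every equilibrium measure is the Haar measure, so there are exceptions to Theorem \ref{thmB}. We call $f$ a \textbf{Kummer example} if there are a birational morphism $X\to X_0$ onto a normal surface and a finite morphism $Y\to X_0$ from a complex torus, such that $f$ descends to an automorphism of $X_0$ which lifts to an automorphism of $Y$.

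\begin{thm}\label{thmC}
Let $f$ and $g$ be loxodromic automorphisms of a smooth complex projective surface, with no common iterate. Then $\mu_f$ and $\mu_g$ are mutually singular, unless $f$ and $g$ are both Kummer examples.
\end{thm}

A subgroup $\Gamma$ of $\Aut(X)$ is \textbf{non-elementary} if it contains two loxodromic elements with no common fixed point on the boundary of the hyperbolic space $\mathbb H\subset\NS(X)_\R$. It is a \textbf{Kummer group} if there is a birational morphism from $X$ to the quotient of a torus $Y$ by a finite group, through which every element of $\Gamma$ is induced by an affine automorphism of $Y$.

\begin{thm}\label{thmD}
Let $X$ be a smooth projective surface and let $\Gamma\subset\Aut(X)$ be a non-elementary group, both defined over $\overline{\mathbb Q}$. If the union of the finite $\Gamma$-orbits is Zariski dense, then $\Gamma$ is a Kummer group.
\end{thm}

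Cantat and Dujardin \cite{CD2} proved this when $\Gamma$ contains a parabolic element. Theorem \ref{thmD} removes that hypothesis, which fails for instance on surfaces with no genus one fibration.

\begin{question}
Does Theorem \ref{thmD} remain true over $\C$?
\end{question}

\subsection{Stable and unstable manifolds}
A loxodromic automorphism fixes two points on the boundary of a hyperbolic space: the Bass--Serre tree when $X=\C^2$, and $\mathbb H$ when $X$ is projective. We say that $f$ and $g$ are \textbf{independent} if their four fixed points are distinct. The above results come from two statements which hold in both settings. Denote by $\min(\mu_f,\mu_g)$ the largest measure dominated by $\mu_f$ and $\mu_g$.

\begin{thm}\label{thmE}
Suppose that $f$ and $g$ are independent. At $\min(\mu_f,\mu_g)$-almost every point $x$, the curves $W^s_f(x)$, $W^u_f(x)$, $W^s_g(x)$ and $W^u_g(x)$ are pairwise transverse.
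\end{thm}

These curves are copies of $\C$. The \textbf{slices} of $f$ are the measures induced by $T_f^+$ on $W^u_f(x)$ and by $T_f^-$ on $W^s_f(x)$. A measure on $\C$ is \textbf{$k$-flat} if it is a positive multiple of the Lebesgue measure of a real linear subspace of dimension $k$.

\begin{thm}\label{thmF}
Suppose that $f$ and $g$ are independent and that $\mu_f$ and $\mu_g$ are not mutually singular. There exists $k\in\{1,2\}$ such that both slices of $f$ are $k$-flat at $\mu_f$-almost every point.
\end{thm}

\subsection{Ingredients of the proofs}
Our starting point is an idea of Nerri\`ere \cite{Ne}. For random products of polynomial automorphisms, he attaches a Green function to the end of the Bass--Serre tree reached by the walk. He shows that the zero loci attached to different ends separate at infinity. Stable manifolds are entire curves inside these loci, so they differ too, and a rigidity theorem of Roda \cite{Ro} applies.

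We apply the same separation to the four ends fixed by $f$ and $g$, and we obtain Theorem \ref{thmE}. In the projective case the Hodge index theorem replaces the normal forms, as in \cite{CD1}. The passage from distinct to transverse curves is an argument of Bedford, Lyubich and Smillie \cite{BLS}, also used in \cite{CD1}.

Roda's theorem is not available to us, because we have no stationary measure. Theorem \ref{thmF} replaces it, and its proof is local. By an inequality of Dinew \cite{Di}, the common part of $\mu_f$ and $\mu_g$ is also charged by a mixed product $T_f^+\wedge T_g^\pm$. Zooming in at a typical point, we obtain a product measure on $\C^2$ which remains a product, with the same first factor, after a shear. Its second factor is then invariant under translations. By recurrence, this factor is itself a slice of $f$.

It remains to study flat slices. In $\C^2$, they would make unstable manifolds exponential polynomials, which is easily excluded. On a projective surface, $2$-flat slices give a Kummer example by a theorem of Cantat and Dupont \cite{CaDu}. From $1$-flat slices we build a rational semiconjugacy from a monomial map to an iterate of $f$, and we show that it cannot exist.

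\subsection{Related results}
For rational functions of one variable, see Levin--Przytycki \cite{LP} on equal Julia sets, and Dujardin--Favre--Gauthier \cite{DFG} on local versions of the problem.

In $\C^2$, Lamy \cite{La} proved that the forward Green function determines $f$ up to iteration. Dujardin and Favre \cite{DF} obtained a common iterate from a Zariski dense set of common periodic points, over number fields. The closest work to Theorems \ref{thmA} and \ref{thmB} is Dujardin's paper \cite{Du3}, which is devoted to the equality $\mu_f=\mu_g$. The fact that equal Julia sets give equivalent measures is observed there. Our Proposition \ref{propHenon} is a simple case of a theorem of Cantat and Dujardin \cite{CD3} on the non-smoothness of slices of Julia sets.

On projective surfaces, \cite{CD2} derives the equality of equilibrium measures from arithmetic equidistribution, and then uses parabolic elements to show that this measure is smooth. We keep the first step and replace the second by Theorem \ref{thmC}. The passage from Kummer examples to a Kummer group also follows \cite{CD2}. The normal families of Section \ref{secProj} are modelled on \cite{CaDu}. The idea of comparing non-singular invariant measures through their tangent measures appears in the work of Hochman \cite{Ho}.

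\subsection{Organization of the paper}
Section \ref{secPesin} collects what we need about Green currents. Theorem \ref{thmE} is proved in Section \ref{secSep} and Theorem \ref{thmF} in Section \ref{secFlat}. We deduce Theorems \ref{thmA} and \ref{thmB} in Section \ref{secPoly}, and Theorems \ref{thmC} and \ref{thmD} in Section \ref{secProj}.

\section{Green currents and Pesin boxes}\label{secPesin}

This section recalls the laminar structure of the equilibrium measure and draws two consequences from it. We drop the index $f$ when no confusion is possible. Our reference for pluripotential theory is \cite{GZ}.

\subsection{Green currents}\label{ssGreen}
The currents $T^\pm$ are positive and closed, have continuous local potentials, and satisfy $f^*T^\pm=\lambda^{\pm1}T^\pm$. Hence $\mu$ gives no mass to pluripolar sets. If $\psi$ is a holomorphic map from a Riemann surface to $X$, the measure $\psi^*T^\pm$ has no atoms and depends continuously on $\psi$.

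When $X=\C^2$, the map $f$ is conjugate to a product of H\'enon maps $(z,w)\mapsto(w,p(w)-az)$ with $a\ne0$ and $\deg p\geq2$, see \cite{FM}. For such a product, $\lambda$ is the degree and $T^\pm=dd^cG^\pm$, where $G^\pm=\lim\lambda^{-n}\log^+\Vert f^{\pm n}\Vert$. These objects are transported to $f$ by the conjugacy. We use the following facts from \cite{BS1,BS3}.
\begin{itemize}
\item $G^\pm$ is continuous, vanishes exactly on $K^\pm$, and is pluriharmonic elsewhere.
\item $G:=\max(G^+,G^-)$ is proper, $(dd^cG)^2=\mu$, and $K$ is the polynomial hull of $J^*$.
\item For a product of H\'enon maps, $K^+$ accumulates on the line at infinity $L_\infty$ only at $I:=[1:0:0]$. If $R$ is large and $V^+:=\{|w|\geq\max(|z|,R)\}$, then $K^-\setminus V^+$ is bounded and
\begin{equation}\label{eqBottcher}
G^+(z,w)=\log|w|+c_0+O(1/|w|)\quad\text{on }V^+.
\end{equation}
\end{itemize}

When $X$ is projective, the classes $\theta^\pm$ of $T^\pm$ are nef, lie in $\NS(X)_\R$, and represent the two fixed points of $f$ on $\partial\mathbb H$, see \cite{Ca2}.

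\subsection{Laminar structure}
By a \textbf{lamination} we mean a compact family of disjoint holomorphic graphs in a coordinate bidisk. A measure $\alpha$ on this family defines a \textbf{uniformly laminar} current $S=\int[D]\,d\alpha(D)$.

If $S$ is dominated by $T^+$ or $T^-$, then its potentials are continuous, since two upper semicontinuous functions with a continuous sum are continuous. In particular $\alpha$ has no atoms. For two such currents and a holomorphic disk $\tau$, we have by \cite{Du1}
\begin{equation}\label{eqGeom}
\tau^*S=\int\tau^*[D]\,d\alpha(D),\qquad S\wedge S'=\iint[D\cap D']\,d\alpha(D)\,d\alpha'(D'),
\end{equation}
where isolated intersections are counted with multiplicity.

\begin{prop}\label{propPesin}
The measure $\mu$ is mixing, with Lyapunov exponents $\chi^u>0>\chi^s$. The following properties hold, as do their stable counterparts.
\begin{enumerate}
\item For almost every $x$, the manifold $W^u(x)$ is the image of an injective holomorphic immersion $\psi^u_x\colon\C\to X$, unique up to affine reparametrization. We choose it measurably in $x$, with $\psi^u_x(0)=x$ and $\Vert(\psi^u_x)'(0)\Vert=1$. It satisfies $(\psi_x^u)^*T^-=0$, and its image lies in $K^-$ if $X=\C^2$.
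\item The slices $m^u_x:=(\psi^u_x)^*T^+$ are, up to normalization, the conditional measures of $\mu$ on unstable manifolds. In particular $0\in\supp m^u_x$, and the preimage of a given $\mu$-null set is $m^u_x$-null, for almost every $x$.
\item Countably many \textbf{Pesin boxes} cover a set of full measure. A Pesin box $P$ is the compact set of intersection points of a vertical and a horizontal lamination of a bidisk, each vertical leaf meeting each horizontal leaf once and transversally. The leaves through almost every $x\in P$ are neighborhoods of $x$ in $W^s(x)$ and $W^u(x)$. The laminations carry uniformly laminar currents $S^+\leq T^+$ and $S^-\leq T^-$ such that $\mu|_P=S^+\wedge S^-$.
\end{enumerate}
\end{prop}

\begin{proof}
See \cite{BLS} for $\C^2$, and \cite{Ca1,Du2} for projective surfaces. An account of the latter case is given in \cite{CaDu}.
\end{proof}

The inequalities $\mu\geq T^+\wedge S^-\geq S^+\wedge S^-$ are equalities on $P$. Therefore
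\begin{equation}\label{eqSlice}
(T^+\wedge[D])|_P=S^+\wedge[D]
\end{equation}
for almost every horizontal leaf $D$, and symmetrically for vertical leaves.

We fix an invariant set $\cR\subset\supp\mu$ of full measure whose points have all these almost sure properties, and visit each box of positive measure infinitely often in both time directions. Applying item (2) countably many times, we may assume that for $x\in\cR$, the slices $m^u_x$ and $m^s_x$ are carried by the preimages of $\cR$.

\subsection{Holonomy}
The next lemma is a global form of the holonomy invariance of \cite{BLS}. We will only need it in Section \ref{secProj}.

\begin{lem}\label{lemHol}
Let $x\in\cR$, let $A\subset(\psi^u_x)^{-1}(\cR)$ be a Borel set, and let $\tau\colon\mathbb D\to X$ be holomorphic. Suppose that $H\colon A\to\mathbb D$ is continuous and injective, with $\tau(H(s))\in W^s(\psi^u_x(s))$ for every $s\in A$. Then $H_*(m^u_x|_A)\leq\tau^*T^+$.
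\end{lem}

\begin{proof}
Fix a box $P$ of positive measure and write $S^+=\int[D']\,d\alpha(D')$. For each $s\in A$ there is $n$ such that $f^n\psi^u_x(s)$ lies in $P$ and its vertical leaf contains $f^n\tau(H(s))$. An unstable manifold contains only countably many horizontal leaves. So we can split $A$ into countably many pieces on which $n$ and the horizontal leaf of $f^n\psi_x^u(s)$ are constant.

On such a piece, \eqref{eqSlice} identifies $\lambda^nm^u_x$ with a restriction of $\alpha$. By \eqref{eqGeom}, its image under $H$ is at most $(f^n\tau)^*S^+\leq\lambda^n\tau^*T^+$. The images of the pieces are disjoint, so we can add these inequalities.
\end{proof}

\section{Separation at infinity}\label{secSep}

We show here that an entire curve cannot be attached to two different boundary points, apart from finitely many algebraic exceptions. We then deduce Theorem \ref{thmE}.

\subsection{The Bass--Serre tree}
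The group $\Aut(\C^2)$ is the amalgamated product of the affine group $\mathrm{Aff}$ and the elementary group $\mathrm{El}$, whose intersection is the stabilizer of $I$ in $\mathrm{Aff}$, see \cite{La}. Let $o$ be the vertex of the Bass--Serre tree fixed by $\mathrm{Aff}$. The edges at $o$ are the cosets $a(\mathrm{Aff}\cap\mathrm{El})$ with $a\in\mathrm{Aff}$, and they correspond bijectively to the points $a(I)$ of $L_\infty$. If $v\neq o$ is a vertex or an end, let $p(v)\in L_\infty$ be the point given by the first edge of the geodesic from $o$ to $v$.

An element of $\mathrm{El}\setminus\mathrm{Aff}$ is holomorphic along $L_\infty\setminus\{I\}$ and sends this set to $I$. So a reduced word $\gamma=a_0e_1a_1\cdots e_ka_k$ with $k\geq1$ is holomorphic along $L_\infty\setminus\{a_k^{-1}(I)\}$ and sends this set to $a_0(I)$. In other words,
\begin{equation}\label{eqContract}
\gamma\big(L_\infty\setminus\{p(\gamma^{-1}o)\}\big)=\{p(\gamma o)\}.
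\end{equation}

The following is the analogue, for periodic ends, of the separation proved in \cite[Section 4]{Ne}.

\begin{prop}\label{propSepAff}
If $f$ and $g$ are independent automorphisms of $\C^2$, then the four sets $K_f^\pm\cap K_g^\pm$ are bounded.
\end{prop}

\begin{proof}
Let $\xi$ be the repelling end of $f$. We claim that $K_f^+$ accumulates on $L_\infty$ only at $p(\xi)$. Write $f=\varphi^{-1}h\varphi$, where $h$ is a product of H\'enon maps, and set $\gamma:=\varphi^{-1}h^{-n}$. Then $K_f^+=\gamma(K_h^+)$. As $n\to\infty$, the vertex $\gamma o=f^{-n}\varphi^{-1}o$ tends to $\xi$, and $\gamma^{-1}o=h^n\varphi o$ tends to the attracting end of $h$. So for large $n$ we have $p(\gamma o)=p(\xi)$ and $p(\gamma^{-1}o)=[0:1:0]\neq I$. Since $K_h^+$ accumulates only at $I$, the claim follows from \eqref{eqContract}.

Let $\xi'\ne\xi$ be the repelling end of $g$. After conjugating $f$ and $g$ simultaneously, we may assume that $o$ lies on the geodesic from $\xi$ to $\xi'$. Then $p(\xi)\neq p(\xi')$, so $K_f^+\cap K_g^+$ is bounded. The other cases follow by taking inverses.
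\end{proof}

\subsection{The N\'eron--Severi space}
Suppose that $X$ is projective. Let $S$ be the sum of two Green currents with non-proportional classes. Its class is nef, and has positive square by the Hodge index theorem. By Kodaira's lemma, it is the class of $\omega+[E]$ for a K\"ahler form $\omega$ and an effective $\R$-divisor $E$. As the potentials of $S$ are continuous, we get
\begin{equation}\label{eqKodaira}
dd^cu=\omega+[E]-S,\qquad u\leq0,
\end{equation}
where $u$ is finite outside $E$. A \textbf{null curve} of $S$ is an irreducible curve $C$ with $[S]\cdot C=0$. Null curves are components of $E$.

\begin{prop}\label{propSepProj}
If $\psi\colon\C\to X$ is holomorphic and non-constant, and $\psi^*S=0$, then $\psi(\C)$ lies in a null curve of $S$.
\end{prop}

\begin{proof}
If $\psi(\C)\not\subset E$, then $u\circ\psi$ is subharmonic and bounded above. So it is constant and $\psi^*\omega=0$, which is absurd. Thus $\psi$ lifts to the normalization of a component $C$ of $E$, where it omits at most two points. The measure induced by $S$ on this normalization has no atoms, so it vanishes. Its mass is $[S]\cdot C$.
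\end{proof}

We denote by $N_f$ the union of the null curves of $T_f^++T_f^-$. These are the curves orthogonal to both $\theta^+$ and $\theta^-$, so $N_f$ is $f$-invariant and contains every periodic curve.

\begin{lem}\label{lemIndep}
Let $X$ be $\C^2$ or a projective surface which is not abelian. Two loxodromic automorphisms of $X$ with no common iterate are independent.
\end{lem}

\begin{proof}
In $\C^2$, Lamy \cite{La} proved that some iterates $f^k$ and $g^k$ generate a free group of rank two whose non-trivial elements are all loxodromic. If they fixed a common end, their commutator would fix a vertex.

In the projective case, $\Aut(X)$ acts on $\mathbb H$ through a discrete group, and the kernel is finite because $X$ is not a torus \cite{Ca2}. In a discrete group, two loxodromic elements with a common fixed point have the same axis. The stabilizer of this axis in $\Aut(X)$ is virtually cyclic.
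\end{proof}

\subsection{Transversality}
The following lemma is essentially \cite[Lemma 6.4]{BLS}.

\begin{lem}\label{lemTang}
Let $D$ be a germ of smooth curve at $x$, tangent to a leaf of a lamination but not contained in it. Then $x$ is isolated among the tangencies of $D$ with the lamination.
\end{lem}

\begin{proof}
Choose coordinates centered at $x$ in which this leaf is $\{w=0\}$ and $D=\{w=\eta(z)\}$. The other leaves passing near $x$ are graphs over the unit disk of functions $\varphi$ with $0<|\varphi|<1$. Harnack's inequality gives $|\varphi'/\varphi|\leq C\log(1/|\varphi|)$ for $|z|\leq1/2$. At a tangency with $z\neq0$, the same inequality holds for $\eta$. This is impossible for small $z$, since the two sides have orders $1/|z|$ and $\log(1/|z|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
Up to taking inverses, it is enough to compare $W^u_f(x)$ and $W^u_g(x)$. Suppose first that they have the same germ at $x$. Gluing them along their common germs gives a connected Riemann surface which contains a copy of $\C$, so it is $\C$ or $\mathbb P^1$. Hence $W^u_f(x)$ lies in $W^u_g(x)$, except maybe for one point.

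If $X=\C^2$, we obtain a non-constant entire curve in $K_f^-\cap K_g^-$, against Proposition \ref{propSepAff}. If $X$ is projective, Proposition \ref{propSepProj} shows that $x$ lies on one of the finitely many null curves of $T_f^-+T_g^-$, and these have measure zero. So the two germs differ almost surely.

Now fix Pesin boxes $P$ for $f$ and $P'$ for $g$. Let $Z$ be the set of points of $P\cap P'$ where the two horizontal leaves are tangent and have different germs. By Lemma \ref{lemTang}, it meets each horizontal leaf of $P$ in a countable set. Since $\mu_f|_P$ is a product of non-atomic measures, $\mu_f(Z)=0$.
\end{proof}

\section{Tangent measures}\label{secFlat}

This section is devoted to Theorem \ref{thmF}. If $m$ is a measure on a vector space, we denote by $m^{(r)}$ its image under $z\mapsto z/r$. Convergence of measures is tested on continuous functions with compact support.

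\subsection{Mixed products}
By assumption, there are Pesin boxes $P$ for $f$ and $P'$ for $g$ such that
$$\nu:=\min(\mu_f|_P,\mu_g|_{P'})\neq0.$$
Let $S_1:=S^+$ and $S_2:=S^-$ be the currents of $P$, and let $S_3,S_4$ be those of $P'$. Denote by $q_{ij}$ the density of the part of $S_i\wedge S_j$ which is absolutely continuous with respect to $\nu$. Note that $q_{12}\geq1$.

\begin{lem}\label{lemMixed}
We have $\sqrt{q_{13}q_{24}}+\sqrt{q_{14}q_{23}}\geq1$ almost everywhere.
\end{lem}

\begin{proof}
Dinew's inequality \cite{Di} says the following. Let $\nu'$ be a measure which gives no mass to pluripolar sets, and let $u,v$ be bounded plurisubharmonic functions with $(dd^cu)^2\geq\nu'$ and $(dd^cv)^2\geq\nu'$. Then $dd^cu\wedge dd^cv\geq\nu'$.

We apply it, with $\nu'=2\nu$, to local potentials of $sS_1+s^{-1}S_2$ and $tS_3+t^{-1}S_4$. Almost everywhere, for all rational $s,t>0$,
$$st\,q_{13}+\frac{q_{24}}{st}+\frac st\,q_{14}+\frac ts\,q_{23}\geq2.$$
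It remains to take the infimum over $st$ and $s/t$.
\end{proof}

After exchanging $S_3$ and $S_4$ if necessary, $q_{13}$ and $q_{24}$ are therefore both positive on a set of positive $\nu$-measure.

\subsection{Rescaling the slices}
Set $A_n(x):=\log\Vert Df^n|_{E^u(x)}\Vert$. By the uniqueness in Proposition \ref{propPesin}.(1),
\begin{equation}\label{eqScale}
f^n\circ\psi^u_x(\zeta)=\psi^u_{f^nx}(\beta\zeta),\qquad|\beta|=e^{A_n(x)}.
\end{equation}

\begin{lem}\label{lemStab}
For almost every $x$, the translations which preserve $m^u_x$ form a real linear subspace of $\C$. The same holds for $m^s_x$.
\end{lem}

\begin{proof}
They form a closed subgroup. Let $\delta(x)\in(0,+\infty]$ be the distance from $0$ to its other connected components. By \eqref{eqScale}, $\delta(f^nx)=e^{A_n(x)}\delta(x)$ tends to infinity. Poincar\'e recurrence forces $\delta=+\infty$.
\end{proof}

The $k$-flatness of $m^u_x$ is an $f$-invariant property, and so is that of $m^s_x$. By ergodicity, each of these four properties holds either everywhere or nowhere on some set $\cR_0\subset\cR$ of full measure. We also require Lemma \ref{lemStab} to hold on $\cR_0$.

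\begin{lem}\label{lemScales}
For almost every $x$, there exist $y,y'\in\cR_0$, radii $r_j\to0$ and constants $c_j,c_j'>0$ such that
$$c_j(m^u_x)^{(r_j)}\to a,\qquad c'_j(m^s_x)^{(r_j)}\to b,$$
where $a$ and $b$ are images of $m^u_y$ and $m^s_{y'}$ under invertible linear maps of $\C$.
\end{lem}

\begin{proof}
Set $B_n:=\log\Vert Df^{-n}|_{E^s(x)}\Vert$ and $\chi:=\min(\chi^u,-\chi^s)$. The increments of $(A_n)$ and $(B_n)$ are bounded by a constant $C$. By Lusin's theorem, the slices vary continuously on a compact set $\Xi\subset\cR_0$ of measure larger than $1-\epsilon$, where $\epsilon:=\chi/(25C)$.

Let $x$ be typical and $T$ large. Every $t\in[T,2T]$ is within $C$ of some $A_n$ and of some $B_{n'}$, with $n,n'\leq3T/\chi$. By the ergodic theorem, at most $6\epsilon T/\chi$ indices in this range have $f^nx\notin\Xi$, and likewise for $f^{-n'}x$. They account for a set of $t$ of length at most $24C\epsilon T/\chi<T$. So we can choose $t,n,n'$ with $f^nx$ and $f^{-n'}x$ in $\Xi$.

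Let $r:=e^{-t}$. By \eqref{eqScale}, the measure $\lambda^n(m^u_x)^{(r)}$ is the image of $m^u_{f^nx}$ under multiplication by a number of modulus between $e^{-C}$ and $e^C$. The same holds on the stable side. We let $T\to\infty$ and extract a subsequence.
\end{proof}

\subsection{Flatness}
We will use the following remark. Let $\Theta$ be a homeomorphism between neighborhoods of $0$ in two closed subsets of $\C^2$, with $\Theta(p)=\ell(p)+o(|p|)$ for an invertible linear map $\ell$. Then, for a measure $m$ on the source and $r_j\to0$,
\begin{equation}\label{eqChange}
c_jm^{(r_j)}\to M\quad\Longleftrightarrow\quad c_j(\Theta_*m)^{(r_j)}\to\ell_*M.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmF}]
Choose a $\nu$-typical point $x\in P\cap P'$ at which $q_{13}$ and $q_{24}$ are positive, and translate the coordinates of $P$ so that $x=0$. Theorem \ref{thmE} and Lemma \ref{lemScales} hold at $x$. By the differentiation theorem for Radon measures \cite[Chapter 2]{Ma}, we may also assume that
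\begin{equation}\label{eqDiff}
\big|S_i\wedge S_j-q_{ij}(x)\nu\big|(B(x,r))=o\big(\nu(B(x,r))\big),
\end{equation}
and that $x$ is a density point of $P$ for the slices on its two leaves.

For $p$ near $x$ on a leaf of $S_i$, we define $\pi_i(p)\in\C$ as follows. If $i\in\{1,4\}$, this leaf crosses $\psi^u_x$ at the small parameter $\pi_i(p)$. If $i\in\{2,3\}$, it crosses $\psi^s_x$ at the small parameter $\pi_i(p)$. Tangent lines vary continuously in a lamination, so
$$\pi_i(p)=\ell_i(p)+o(|p|),$$
where $\ell_i$ is a linear form whose kernel is tangent to the leaf of $S_i$ at $x$. The pair $(\ell_1,\ell_2)$ is dual to the basis $((\psi^u_x)'(0),(\psi^s_x)'(0))$. Since the four leaves are transverse,
$$\ell_3=\ell_2+\kappa\ell_1,\qquad\ell_4=\ell_1+\kappa'\ell_2,\qquad\kappa\kappa'\neq0.$$

Let $\alpha_i$ be the transverse measure of $S_i$ in the parameter $\pi_i$. Near $x$, the map $(\pi_i,\pi_j)$ is a homeomorphism from the intersection of the two laminations to the product of their parameter sets. By \eqref{eqGeom}, it sends $S_i\wedge S_j$ to $\alpha_i\otimes\alpha_j$.

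By \eqref{eqSlice}, $\alpha_1$ and $\alpha_2$ are the restrictions of $m^u_x$ and $m^s_x$ to sets of density one at $0$. Hence $c_j\alpha_1^{(r_j)}\to a$ and $c'_j\alpha_2^{(r_j)}\to b$. By \eqref{eqChange}, the measures $c_jc_j'(S_1\wedge S_2)^{(r_j)}$ converge to $a\otimes b$ in the coordinates $(\ell_1,\ell_2)$. By \eqref{eqDiff}, the measures $c_jc'_j(S_1\wedge S_3)^{(r_j)}$ converge to $q$ times this limit, where $q:=q_{13}(x)/q_{12}(x)>0$. Applying \eqref{eqChange} again, we get for all test functions $\phi,\phi'$ on $\C$
$$c_j\alpha_1^{(r_j)}(\phi)\cdot c_j'\alpha_3^{(r_j)}(\phi')\longrightarrow q\int\phi(s)\left(\int\phi'(t+\kappa s)\,db(t)\right)da(s).$$
The first factor tends to $a(\phi)$, and the second does not depend on $\phi$. So the inner integral, which is continuous in $s$, is constant on $\supp a$. As $0\in\supp a$, the measure $b$ is invariant under translation by every element of $\kappa\supp a$. In the same way, using $S_2\wedge S_4$, the measure $a$ is invariant under translation by every element of $\kappa'\supp b$.

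Let $H_a,H_b$ be the groups of translations preserving $a,b$. They are linear subspaces by Lemma \ref{lemStab}. Let $V_a\supset H_a$ and $V_b\supset H_b$ be the real spans of the supports. We have shown that
$$\dim V_a\leq\dim H_b\leq\dim V_b\leq\dim H_a\leq\dim V_a.$$
So these dimensions have a common value $k$, and $k\neq0$ because $a$ has no atoms. Thus $m^u_y$ and $m^s_{y'}$ are $k$-flat. By the choice of $\cR_0$, almost all slices are $k$-flat.
\end{proof}

\section{Polynomial automorphisms}\label{secPoly}

We now take $X=\C^2$. We rule out flat slices, and then we prove Theorems \ref{thmB} and \ref{thmA}.

\subsection{Exponential polynomials}

\begin{lem}\label{lemExp}
Let $h$ be a product of H\'enon maps, and let $\psi=(\psi_1,\psi_2)\colon\C\to K_h^-$ be holomorphic. Suppose that
$$G_h^+(\psi(\zeta))=\max(c_+\im\zeta,-c_-\im\zeta)$$
with $c_+>0$ and $c_-\geq0$. Then $\psi_2(\zeta)=Ae^{-ic_+\zeta}+B+Ce^{ic_-\zeta}$, with $A\neq0$.
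\end{lem}

\begin{proof}
The map $\psi$ is bounded wherever $G_h^+\circ\psi$ is bounded, and $\psi(\zeta)\in V^+$ when $\im\zeta$ is large. There, by \eqref{eqBottcher}, the function $F:=e^{ic_+\zeta}\psi_2$ does not vanish and $\log|F|=-c_0+O(e^{-c_+\im\zeta})$. The gradient estimate for harmonic functions gives $F'=O(e^{-c_+\im\zeta})$. Hence $F=A+O(e^{-c_+\im\zeta})$ for some $A\neq0$, and $\psi_2-Ae^{-ic_+\zeta}$ is bounded on the upper half-plane.

Likewise $\psi_2-Ce^{ic_-\zeta}$ is bounded on the lower half-plane, where we take $C=0$ if $c_-=0$. So $\psi_2-Ae^{-ic_+\zeta}-Ce^{ic_-\zeta}$ is a bounded entire function.
\end{proof}

\begin{prop}\label{propHenon}
No unstable slice of a loxodromic automorphism of $\C^2$ is $1$-flat or $2$-flat.
\end{prop}

\begin{proof}
We may assume that $f=h_k\cdots h_1$ is a product of H\'enon maps. Let $\psi$ parametrize an unstable manifold with a flat slice. The function $G^+\circ\psi$ vanishes on the support of its Laplacian, so this support is not $\C$. After a rotation, it is $\R$. On each half-plane, $G^+\circ\psi$ is non-negative and harmonic, and it vanishes on the boundary. So it is a multiple of $|\im\zeta|$ there. Up to changing $\zeta$ into $-\zeta$, Lemma \ref{lemExp} applies to $\psi$.

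The lemma also applies to $h_k^{-1}\circ\psi$ and the product $h_{k-1}\cdots h_1h_k$, and the second coordinate of $h_k^{-1}\circ\psi$ is $\psi_1$. Thus $\psi_1$ and $\psi_2$ are finite sums of exponentials $e^{ic\zeta}$. Let $\Lambda\subset\R$ be the group generated by their frequencies $c$. As $f^{-n}$ is polynomial, the frequencies of $f^{-n}\circ\psi$ lie in $\Lambda$. By Lemma \ref{lemExp} again, $-c_+/\lambda^n$ is one of them. So $c_+\neq0$ is divisible in $\Lambda$ by all powers of the integer $\lambda\geq 2$. This is impossible in a finitely generated subgroup of $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The automorphisms are independent by Lemma \ref{lemIndep}. If their measures were not mutually singular, Theorem \ref{thmF} would contradict Proposition \ref{propHenon}.
\end{proof}

\subsection{Equal Julia sets}

\begin{proof}[Proof of Theorem \ref{thmA}]
Taking polynomial hulls, we get $K_f=K_g$ in all three cases. Let $C$ be the maximum of $G_g$ on $\{G_f\leq1\}$. We have $(dd^cG_f)^2=0$ on the bounded open set $\{0<G_f<1\}$, and $G_g\leq CG_f$ on its boundary. By the comparison principle, $G_g\leq CG_f$ on $\{G_f<1\}$.

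For bounded plurisubharmonic functions, one has $(dd^c\max(u,v))^2\geq\mathbf 1_{\{u\geq v\}}(dd^cu)^2$, see \cite{GZ}. Take $u=G_g$ and $v=CG_f$, which both vanish on the support of $\mu_g$. We obtain $C^2\mu_f\geq\mu_g$, and Theorem \ref{thmB} provides a common iterate.
\end{proof}

\section{Projective surfaces}\label{secProj}

From now on $X$ is projective. Most of this section is spent on the following statement, from which we derive Theorems \ref{thmC} and \ref{thmD}.

\begin{prop}\label{propReal}
The stable and unstable slices of a loxodromic automorphism of $X$ cannot both be $1$-flat almost everywhere.
\end{prop}

Assume that they are. We shrink $\cR$, keeping the properties of Section \ref{secPesin}, so that it avoids $N_f$ and all its slices are $1$-flat.

Let $\cB^u$ be the set of affine reparametrizations $\psi$ of the maps $\psi^u_x$, $x\in\cR$, such that $\psi^*T^+=\Leb_\R$. Define $\cB^s$ similarly. Two elements of $\cB^u$ either have disjoint images or differ by $\zeta\mapsto\pm\zeta+c$ with $c\in\R$. Every $x\in\cR$ is $\psi(0)$ for some $\psi\in\cB^u$. Conversely, if $\psi\in\cB^u$ then $\psi(s)\in\cR$ for almost every real $s$.

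\subsection{A normal family}

\begin{lem}\label{lemNormal}
Let $\psi,\psi_n\in\cB^u$ with $\psi_n(0)\to\psi(0)\in\cR$. After replacing some of the $\psi_n(\zeta)$ by $\psi_n(-\zeta)$, we have $\psi_n\to\psi$ on a disk around $0$ which depends only on $\psi$. The same holds for $\cB^s$.
\end{lem}

\begin{proof}
The intersection matrix of $N_f$ is negative definite by the Hodge index theorem. Let $\pi\colon X\to X'$ be its contraction, given by Grauert's theorem. We claim that the family $\pi\circ\cB^u$ is normal.

Otherwise, the Brody--Zalcman lemma yields a non-constant entire curve in $X'$, as a limit of maps $\pi\circ\phi_n(\zeta_n+\rho_n\zeta)$ with $\phi_n\in\cB^u$ and $\rho_n\to0$. It lifts to an entire curve $\phi$ in $X$, and the convergence takes place in $X$ outside a discrete set. The pull-back of $T^++T^-$ by the $n$-th map has mass at most $2R\rho_n$ on the disk of radius $R$. So $\phi^*(T^++T^-)=0$. By Proposition \ref{propSepProj}, $\pi\circ\phi$ is constant. This proves the claim.

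Since $\psi(0)\notin N_f$, the sequence $(\psi_n)$ is therefore normal in $X$ on a fixed disk. Let $\psi_\infty$ be a limit, and let $w=0$ be an equation of the germ of $\psi$ at $0$. Suppose that $w\circ\psi_\infty\not\equiv0$. Hurwitz's theorem gives $\psi_n(\zeta_n)=\psi(\zeta_n')$ with $\zeta_n,\zeta_n'\to0$. Then $\psi_n(\zeta)=\psi(\pm\zeta+c_n)$ with $c_n\to0$, so $w\circ\psi_\infty\equiv0$ after all.

Hence $\psi_\infty=\psi\circ\vartheta$ for a germ $\vartheta$ fixing $0$, and $\vartheta^*\Leb_\R=\Leb_\R$. So $\vartheta$ is real with $|\vartheta'|=1$ on $\R$, that is, $\vartheta(\zeta)=\pm\zeta$.
\end{proof}

\subsection{Flat charts}
A \textbf{flat chart} at $x$ is a germ of biholomorphism $\Phi\colon(\C^2,0)\to(X,x)$ such that $\Phi(\cdot,0)\in\cB^u$, and $\Phi(s,\cdot)\in\cB^s$ for almost every small real $s$. By the identity principle, two flat charts at $x$ differ by a map $(s,t)\mapsto(\pm s,\pm t)$. If $\Phi$ is a flat chart at $x$, then $f\circ\Phi(s/\lambda,\lambda t)$ is a flat chart at $f(x)$.

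\begin{lem}\label{lemChart}
Every $x\in\cR$ has a flat chart $\Phi$, which extends to a meromorphic map $\C^2\dashrightarrow X$. Every $x'\in\cR$ close to $x$ is $\Phi(p)$ for a small $p\in\R^2$, and $\Phi(p+\cdot)$ is a flat chart at $x'$.
\end{lem}

\begin{proof}
Let $\upsilon_0\in\cB^u$ and $\sigma_0\in\cB^s$ send $0$ to $x$, and choose coordinates in which they parametrize the two axes. By Lemma \ref{lemNormal}, there is a neighborhood $U$ of $x$ such that every $\sigma\in\cB^s$ with $\sigma(0)\in U$ is, up to sign, close to $\sigma_0$ on a fixed disk. We always choose this sign. These curves define almost vertical graphs in a fixed bidisk, which are disjoint or equal. By Hurwitz's theorem, their closure is a lamination $\mathcal V$. We define a horizontal lamination $\mathcal H$ in the same way. Each leaf of $\mathcal V$ meets each leaf of $\mathcal H$ once.

Fix $\epsilon>0$ with $\upsilon_0([-2\epsilon,2\epsilon])\subset U$. Let $\upsilon,\upsilon'\in\cB^u$, with $\upsilon(0)$ and $\upsilon'(0)$ very close to $x$. Almost every point of $\upsilon([-2\epsilon,2\epsilon])$ lies on a leaf of $\mathcal V$, hence every point does. The holonomy along $\mathcal V$ from $\upsilon$ to $\upsilon'$ is a continuous injection $H\colon[-2\epsilon,2\epsilon]\to\C$, close to the identity. Lemma \ref{lemHol} gives $H_*\Leb\leq\Leb_\R$. So $H$ is real and increasing, and does not decrease lengths. The same is true of the holonomy from $\upsilon'$ to $\upsilon$. Therefore $H$ is a real translation on $[-\epsilon,\epsilon]$. The symmetric statement holds along $\mathcal H$.

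For almost all small real $s$ and $t$, let $\sigma_s\in\cB^s$ and $\upsilon_t\in\cB^u$ satisfy $\sigma_s(0)=\upsilon_0(s)$ and $\upsilon_t(0)=\sigma_0(t)$. The holonomies from $\upsilon_0$ to $\upsilon_t$ and from $\sigma_0$ to $\sigma_s$ fix $0$, so they are the identity. This means that
$$\Phi(s,t):=\upsilon_t(s)=\sigma_s(t).$$
This map is uniformly Lipschitz in each variable. Taking limits, it extends to a bounded separately holomorphic map on $(D\times J)\cup(J\times D)$, where $D$ is a disk and $J$ is a real interval around $0$. By Bernstein's theorem, it is holomorphic near the origin, see \cite{JP}. Its differential at $0$ is invertible, so it is a flat chart.

Rothstein's theorem \cite{Rot,Sh} says that a meromorphic function on $\Omega\times D$, with $\Omega\subset\C$ a domain, extends meromorphically to $\Omega\times\C$ as soon as its restriction to $\{s\}\times D$ extends meromorphically to $\C$ for a non-polar set of $s$. We apply it to the rational functions of $\Phi$, first in one variable and then in the other. This extends $\Phi$ to $\C^2$.

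Finally, let $\upsilon\in\cB^u$ and $\sigma\in\cB^s$ send $0$ to $x'$. The holonomies from $\upsilon$ to $\upsilon_0$ and from $\sigma$ to $\sigma_0$ are translations by small real numbers $s'$ and $t'$. For almost every small $s$, the leaves of $\upsilon$ and $\sigma_s$ thus meet at $\upsilon(s-s')=\sigma_s(t')=\Phi(s,t')$. So $\Phi(s'+\cdot,t')=\upsilon$, and we take $p=(s',t')$.
\end{proof}

\subsection{A monomial model}
We fix such a map $\Phi$.

\begin{lem}\label{lemLattice}
The real periods of $\Phi$ form a lattice $\Lambda$ of $\R^2$. After a small real translation of the variables, there exist an iterate $F$ of $f$ and $\Delta>1$ such that
$$F\circ\Phi=\Phi\circ L,\qquad L(s,t)=(\Delta s,t/\Delta),\qquad F^*T^\pm=\Delta^{\pm1}T^\pm.$$
\end{lem}

\begin{proof}
Let $Q:=[-\epsilon,\epsilon]^2$ be so small that $\Phi$ is biholomorphic near $2Q$. Choose a neighborhood $U$ of $x$ in which the last assertion of Lemma \ref{lemChart} holds with $p\in Q$. Suppose that $x'=\Phi(p)$ and $f^nx'=\Phi(p')$ are both in $U\cap\cR$. Comparing two flat charts at $f^nx'$, we get $f^n\circ\Phi=\Phi\circ L$, where $L$ is real affine, $L(p)=p'$, and the linear part of $L$ is $\mathrm{diag}(\pm\lambda^n,\pm\lambda^{-n})$. Let $\mathcal L_n$ be the set of maps $L$ obtained in this way.

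For each $L\in\mathcal L_n$, the set $Q\cap L^{-1}Q$ lies in a vertical strip of width $2\epsilon\lambda^{-n}$. As $\mu$ gives no mass to holomorphic disks, the mass of $\Phi(Q\cap L^{-1}Q)$ tends to $0$ uniformly. On the other hand, $\mu(U\cap f^{-n}U)\to\mu(U)^2>0$. So the cardinality of $\mathcal L_n$ tends to infinity.

If $L,L'\in\mathcal L_n$ have the same linear part, then $L'(0)-L(0)$ is a period of $\Phi$, whose second coordinate has modulus at most $4\epsilon$. So $\Lambda$ has infinitely many points in a horizontal strip. It is discrete, and it contains no non-zero horizontal vector since $\Phi(\cdot,0)$ is injective. Hence it has rank two.

For large $n$, any $L\in\mathcal L_n$ has its fixed point in $2Q$. We move the origin there, and we replace $L$ and $f^n$ by their squares.
\end{proof}

The map $L$ preserves $\Lambda$, so it acts on $\mathbb T:=\C^2/\Lambda\simeq(\C^*)^2$.

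\begin{lem}\label{lemRational}
The map $\Phi\colon\mathbb T\dashrightarrow X$ is rational.
\end{lem}

\begin{proof}
The currents $\Phi^*T^\pm$ extend across the isolated indeterminacy points of $\Phi$, and $L^*$ multiplies them by $\Delta^{\pm1}$. As $\det L=1$, the action of $L$ on $H^2(\mathbb T,\R)$ is trivial. So these currents are exact. Since $\mathbb T$ is Stein, they have global plurisubharmonic potentials $v^\pm$.

The average $\bar v^+$ of $v^+$ over $\R^2/\Lambda$ is a convex function of $(y_1,y_2):=(\im s,\im t)$, and $\bar v^+(\Delta y_1,y_2/\Delta)-\Delta\bar v^+(y_1,y_2)$ is affine. Restrict $\bar v^+$ to one axis, and let $\iota(R)$ be the increase of its slope between $-R$ and $R$. We have $\iota(\Delta R)=\iota(R)$ on the first axis, and $\iota(\Delta R)=\Delta^{-2}\iota(R)$ on the second. So $\iota$ is bounded in both cases. By convexity, $\bar v^+(y)\leq C(1+|y|)$ on $\R^2$. The same holds for $\bar v^-$.

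Let $u$ be given by \eqref{eqKodaira} for $S=T^++T^-$. The function $v:=u\circ\Phi+v^++v^-$ satisfies $dd^cv\geq\Phi^*\omega$. Its average $\bar v$ is convex and grows at most linearly, so its slopes are bounded. Let $(z_1,z_2)$ be multiplicative coordinates on $\mathbb T$. By Jensen's formula, the mean over $\arg z_2$ of the mass of $dd^cv$ on $\C^*\times\{z_2\}$ is the total increase of a slope of $\bar v$, so it is finite. Thus $\Phi$ has finite area on almost every such curve, and its restriction there is rational. The same is true in the other variable. A separately rational meromorphic map is rational \cite[Chapter IX]{BM}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propReal}]
The curve $\psi(\zeta):=\Phi(\zeta,0)$ is not constant, and $F\circ\psi(\zeta)=\psi(\Delta\zeta)$. By Lemma \ref{lemRational}, its homogeneous coordinates in a projective embedding are finite sums of exponentials $e^{ic\zeta}$ with $c\in\R$. So there exist $x_\infty\in X$ and $\delta>0$ such that $d(\psi(iy),x_\infty)=O(e^{-\delta y})$ as $y\to+\infty$. The point $x_\infty$ is fixed by $F$. If $M$ is a Lipschitz constant for $F^{-1}$, then for every $y>0$,
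$$d(\psi(iy),x_\infty)\leq M^n\,d(\psi(i\Delta^ny),x_\infty)\xrightarrow[n\to\infty]{}0.$$
Hence $\psi$ is constant, a contradiction.
\end{proof}

\subsection{Kummer groups}

\begin{proof}[Proof of Theorem \ref{thmC}]
On an abelian surface, every automorphism is a Kummer example. Otherwise, $f$ and $g$ are independent by Lemma \ref{lemIndep}. Suppose that their measures are not mutually singular. By Theorem \ref{thmF} and Proposition \ref{propReal}, the slices of $f$ are $2$-flat.

If $c(x)$ is the density of $m^u_x$, then \eqref{eqScale} gives $e^{2A_n(x)}c(f^nx)=\lambda^nc(x)$. By recurrence, $\chi^u=\frac12\log\lambda$. Likewise $\chi^s=-\frac12\log\lambda$. Cantat and Dupont \cite{CaDu} proved that these two equalities hold if and only if $\mu_f$ is absolutely continuous, and that $f$ is then a Kummer example. The same argument applies to $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
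Choose a loxodromic $f\in\Gamma$ for which $N_f$ has the fewest components. We first show that $N_f$ is $\Gamma$-invariant. Let $\gamma\in\Gamma$ be such that $\gamma^*\theta^+\notin\R\theta^-$. For large $n$, the map $h_n:=f^n\gamma f^n$ is loxodromic, and its suitably normalized classes $\theta_n^\pm$ tend to $\theta^\pm$. With $E$ as in \eqref{eqKodaira}, the class $\theta^+_n+\theta^-_n-[E]$ is ample, so $N_{h_n}\subset E$. By continuity of the intersection numbers, $N_{h_n}\subset N_f$. Minimality gives equality, so $h_n$ and $\gamma$ preserve $N_f$. The excluded elements $\gamma$ lie in one coset of a subgroup of infinite index, hence the others generate $\Gamma$.

Next, let $g$ be a conjugate of $f$ in $\Gamma$ which is independent of $f$, and let $\mathbf k\subset\C$ be a number field over which $X$, $f$ and $g$ are defined. Periodic points of $f$ outside $N_f$ are isolated among points of the same period, so they are algebraic. We can thus find common periodic points $x_j\in X(\overline{\mathbf k})$ of $f$ and $g$ which eventually leave every proper subvariety. For such a sequence, the uniform measures on the Galois orbits of the $x_j$ converge to $\mu_f$. This follows from Yuan's theorem \cite{Yu} and Kawaguchi's canonical heights \cite{Ka}, see \cite{CD2}. They also converge to $\mu_g$. By Theorem \ref{thmC}, $f$ is a Kummer example.

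Let $X\to X_0\leftarrow Y$ be the corresponding morphisms. Curves on a torus have non-negative self-intersection, so the lift of $f$ to $Y$ has no periodic curve. This has two consequences. First, $X\to X_0$ contracts exactly $N_f$, so $\Gamma$ acts on $X_0$. Second, $Y\to X_0$ is unramified over the smooth locus of $X_0$.

The universal cover of this locus is therefore the complement of a discrete set in $\C^2$. By Hartogs' theorem, the deck group $\Pi$ and the lifts of the elements of $\Gamma$ act on $\C^2$. An automorphism of $\C^2$ which normalizes a cocompact lattice of translations is affine, because its differential is periodic. Since $\Pi$ contains the lattice of $Y$ with finite index, $\Pi$ is a group of affine maps. Its subgroup of translations $\Lambda_0$ is the set of elements with a finite conjugacy class, so it is normalized by the lifts of $\Gamma$. These lifts induce affine automorphisms of the torus $\C^2/\Lambda_0$, whose quotient by $\Pi/\Lambda_0$ is $X_0$.
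\end{proof}

\begin{thebibliography}{CaDu}

\bibitem[BLS]{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993).

\bibitem[BS1]{BS1} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991).

\bibitem[BS3]{BS3} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. III: Ergodicity, exponents and entropy of the equilibrium measure}, Math. Ann. 294 (1992).

\bibitem[BM]{BM} S. Bochner and W. T. Martin, \emph{Several complex variables}, Princeton University Press, 1948.

\bibitem[Ca1]{Ca1} S. Cantat, \emph{Dynamique des automorphismes des surfaces K3}, Acta Math. 187 (2001).

\bibitem[Ca2]{Ca2} S. Cantat, \emph{Dynamics of automorphisms of compact complex surfaces}, in Frontiers in complex dynamics, Princeton University Press, 2014.

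\bibitem[CD1]{CD1} S. Cantat and R. Dujardin, \emph{Random dynamics on real and complex projective surfaces}, J. Reine Angew. Math. 802 (2023).

\bibitem[CD2]{CD2} S. Cantat and R. Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, Compos. Math. 160 (2024).

\bibitem[CD3]{CD3} S. Cantat and R. Dujardin, \emph{Some rigidity results for polynomial automorphisms of $\C^2$}, preprint, 2024.

\bibitem[CaDu]{CaDu} S. Cantat and C. Dupont, \emph{Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Di]{Di} S. Dinew, \emph{An inequality for mixed Monge--Amp\`ere measures}, Math. Z. 262 (2009).

\bibitem[Du1]{Du1} R. Dujardin, \emph{Sur l'intersection des courants laminaires}, Publ. Mat. 48 (2004).

\bibitem[Du2]{Du2} R. Dujardin, \emph{Laminar currents and birational dynamics}, Duke Math. J. 131 (2006).

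\bibitem[Du3]{Du3} R. Dujardin, \emph{Polynomial automorphisms of $\C^2$ with the same equilibrium measure}, arXiv:2610.37600.

\bibitem[DF]{DF} R. Dujardin and C. Favre, \emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms}, J. Eur. Math. Soc. 19 (2017).

\bibitem[DFG]{DFG} R. Dujardin, C. Favre and T. Gauthier, \emph{When do two rational functions have locally biholomorphic Julia sets?}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem[FM]{FM} S. Friedland and J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, European Mathematical Society, 2017.

\bibitem[Ho]{Ho} M. Hochman, \emph{Geometric rigidity of $\times m$ invariant measures}, J. Eur. Math. Soc. 14 (2012).

\bibitem[JP]{JP} M. Jarnicki and P. Pflug, \emph{Separately analytic functions}, European Mathematical Society, 2011.

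\bibitem[Ka]{Ka} S. Kawaguchi, \emph{Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint}, Amer. J. Math. 130 (2008).

\bibitem[La]{La} S. Lamy, \emph{L'alternative de Tits pour $\Aut[\C^2]$}, J. Algebra 239 (2001).

\bibitem[LP]{LP} G. Levin and F. Przytycki, \emph{When do two rational functions have the same Julia set?}, Proc. Amer. Math. Soc. 125 (1997).

\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[Ne]{Ne} A. Nerri\`ere, \emph{Random dynamics of plane polynomial automorphisms}, arXiv:2605.02459.

\bibitem[Ro]{Ro} M. Roda, \emph{Classifying hyperbolic ergodic stationary measures on compact complex surfaces with large automorphism group}, preprint, 2024.

\bibitem[Rot]{Rot} W. Rothstein, \emph{Ein neuer Beweis des Hartogsschen Hauptsatzes und seine Ausdehnung auf meromorphe Funktionen}, Math. Z. 53 (1950).

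\bibitem[Sh]{Sh} B. Shiffman, \emph{Separate analyticity and Hartogs theorems}, Indiana Univ. Math. J. 38 (1989).

\bibitem[Yu]{Yu} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\end{thebibliography}

\end{document}
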